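# The minimax rate for recovering a filament from Gaussian noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We observe $n$ points from an unknown compact $d$-dimensional $C^\beta$ submanifold of $\mathbb R^D$, each perturbed by $N(0,\sigma^2I)$ noise. We determine the minimax Hausdorff risk up to constants, uniformly over all $n\ge1$ and $\sigma\ge0$. It is $N^{-\beta}$, where
$$N^d\log(eN)\,(1+\sigma^2N^{2\beta})\,(1+\sigma^2N)^N=n .$$
For fixed $\sigma>0$ this is $(\log\log n/\log n)^\beta$. For $\sigma\le1$ the rate is attained without knowing $\sigma$, together with honest confidence sets of optimal radius. When unbounded manifolds are allowed, the rate at fixed $\sigma$ is $(\log n)^{-\beta/2}$.

## 1. Introduction

Li and Ghosal [11] obtain contraction rates and credible sets for filaments defined as ridges of a function. A main reason for studying ridges, recalled in their introduction, is that a ridge is a surrogate for a hidden curve or manifold $M$ around which the data scatter. The surrogate is biased by curvature. Genovese, Perone-Pacifico, Verdinelli and Wasserman [7] bound the distance from the estimated ridge to $M$ by a multiple of $(\log n/n)^{2/(D+8)}+\sigma^2\log(1/\sigma)$.

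We address the underlying question: how accurately can $M$ itself be recovered, and how small can a confidence set for it be? The best previous results that I know of are the following.

* **No noise.** For $C^2$ manifolds the minimax rate is $(\log n/n)^{2/d}$ [6, 9]. For $C^k$ manifolds it is $n^{-k/d}$ up to logarithmic factors [1].
* **Bounded noise.** Regression-type upper bounds are known when the data are uniform on a tube around $M$ [2].
* **Small Gaussian noise.** Error $O(\sigma^2)$ is attained with roughly $\sigma^{-(d+4)}$ observations in [4], and with $\sigma^{-(3d+5)}$ observations by a mean-shift step in [10]. Error $O(\sigma^2\log(1/\sigma))$ is attained with $\sigma^{-(d+3)}$ observations in [15].
* **Fixed Gaussian noise.** For possibly unbounded manifolds of positive reach, [6] proves a lower bound $1/\log n$ and an upper bound $(\log n)^{-1/2+\delta}$. Under a convex-position assumption, [5] attains error $\epsilon$ with a sample size exponential in $\sigma^2/\epsilon^2$. For compact supports without smoothness, [3] attains $(\log\log n)^C/\log n$, even for unknown noise under an identifiability condition. That paper also shows that the tails of the signal affect the rate.

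We give matching upper and lower bounds for every noise level and every smoothness $\beta>1$, with no logarithmic gap.

## 2. Results

Fix $1\le d<D$ and $\beta>1$, and put $\ell=\lceil\beta\rceil-1$. The $C^\beta$ norm is the maximum of the sup norms of the derivatives of order at most $\ell$ and the $(\beta-\ell)$-Hölder seminorms of those of order $\ell$. Balls $B(x,t)$ are closed. A *frame* is an orthogonal matrix $[E\ F]$ in which $E$ has $d$ columns.

A nonempty closed set $M\subset\mathbb R^D$ is an *$(r,L)$-manifold* if each $z\in M$ has a chart
$$\Phi_z(t)=z+E_zt+F_zf_z(t),\qquad t\in\mathbb R^d,\ |t|\le r,$$
whose image lies in $M$ and contains $M\cap B(z,r)$. Here $[E_z\ F_z]$ is a frame, $f_z(0)=0$, $Df_z(0)=0$ and $\|f_z\|_{C^\beta}\le L$. For $\beta=2$ this covers manifolds without boundary whose reach is bounded below.

Let $\mathcal G$ be the set of probability measures $G$ whose support $M\subset B(0,1)$ is an $(r,L)$-manifold and whose density with respect to the volume measure of $M$ lies in $[a,b]$. **No smoothness of the density is assumed.** For the lower bounds only, $r,a>0$ are taken small enough and $L,b$ large enough in terms of $d,D,\beta$.

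We observe
$$Y_i=X_i+\sigma Z_i,\qquad X_i\sim G,\quad Z_i\sim N(0,I_D),\qquad i=1,\dots,n,$$
with all $X_i,Z_i$ independent. Unless stated otherwise, constants depend only on $d,D,\beta,r,L,a,b$. For $N\ge1$ define
$$\psi_\sigma(N)=N^d(1+\sigma^2N^{2\beta})(1+\sigma^2N)^N,\qquad \Psi_\sigma(N)=\log(eN)\,\psi_\sigma(N),$$
$$N_*=N_*(n,\sigma)=\min\{N\ge1:\Psi_\sigma(N)\ge n\}.$$

**Theorem 1 (minimax rate).** *For all $n\ge1$ and $\sigma\ge0$,*
$$cN_*^{-\beta}\le\inf_{\hat M}\sup_{G\in\mathcal G}\mathbb E\,\mathrm{Haus}(\hat M,M)\le CN_*^{-\beta}.$$
*Moreover, every estimator has error at least $cN_*^{-\beta}$ with probability at least $1/4$ under some $G\in\mathcal G$.*

Put $\bar n=n/\log n$ and $q=2\beta+d-2$. For large $n$ and $\sigma\le1$ there are four regimes, verified in the Appendix.

| Noise level | Minimax rate |
|---|---|
| $0\le\sigma\le\bar n^{-\beta/d}$ | $\bar n^{-\beta/d}$ |
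| $\bar n^{-\beta/d}\le\sigma\le\bar n^{-1/q}$ | $(\sigma^2/\bar n)^{\beta/(2\beta+d)}$ |
| $\bar n^{-1/q}\le\sigma\le(\log n)^{-1/2}$ | $\big(\sigma^2/\log(e\bar n\sigma^q)\big)^{\beta/2}$ |
| $(\log n)^{-1/2}\le\sigma\le1$ | $\big(\log(e\sigma^2\log n)/\log n\big)^{\beta}$ |

Three consequences can be compared with earlier work.

* For $\beta=2$ and small $\sigma$, error $O(\sigma^2)$ is attainable if and only if $n\gtrsim\sigma^{-(d+2)}\log(1/\sigma)$.
* The order $\sigma^2$ is not a barrier. If $n=\sigma^{-k}$ with fixed $k>q$, the optimal error is $(\sigma^2/\log(1/\sigma))^{\beta/2}$.
* At fixed $\sigma>0$, compact $C^2$ manifolds have rate $(\log\log n/\log n)^2$. The often-quoted lower bound $1/\log n$ therefore does not hold for this class.

**Theorem 2 (unknown noise and confidence sets).** *A single estimator, not depending on $\sigma$, attains the upper bound of Theorem 1 for all $\sigma\in[0,1]$. For each $\alpha\in(0,1)$ there are statistics $\hat M,\hat\rho$, not depending on $\sigma$, such that for all $n$, $G\in\mathcal G$ and $\sigma\in[0,1]$,*
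$$\mathbb P\big(\mathrm{Haus}(\hat M,M)\le\hat\rho\le C_\alpha N_*(n,\sigma)^{-\beta}\big)\ge1-\alpha .$$

Next let $\mathcal G_{\rm loc}$ consist of probability measures on possibly unbounded $(r,L)$-manifolds $M$ that meet $B(0,1)$, with density in $[a,b]$ on $M\cap B(0,2)$. Use the local loss
$$\mathrm{Haus}_{\rm loc}(\hat M,M)=\max\Big\{\sup_{x\in M\cap B(0,1)}\mathrm{dist}(x,\hat M),\ \sup_{x\in\hat M\cap B(0,1)}\mathrm{dist}(x,M)\Big\}.$$

**Theorem 3 (unbounded manifolds).** *For fixed known $\sigma>0$, the minimax risk over $\mathcal G_{\rm loc}$ is of exact order $(\log n)^{-\beta/2}$.*

For $\beta=2$ this closes the gap in [6] in favour of the lower bound, up to a boundary convention. They intersect both sets with the window, which makes the loss discontinuous when $M$ grazes its boundary, and they impose the density bounds only inside the window.

We also obtain the analogue, for the hidden filament, of the Bayesian results of [11]. Let $W_2$ denote the Wasserstein distance.

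**Corollary 4.** *Fix a known $\sigma>0$ and a true $G_0\in\mathcal G$ with support $M_0$. Let $\Pi$ be a prior on $\mathcal G$ with $\Pi(W_2(G,G_0)\le t)\ge\exp(-t^{-k})$ for some $k>0$ and all small $t$. Then the posterior contracts at $M_0$ in Hausdorff distance at the minimax rate $(\log\log n/\log n)^\beta$. There is a data-dependent Hausdorff ball with radius of this order whose credibility and coverage both tend to one.*

The estimators use polynomially many arithmetic operations in $n$ for fixed $D,\beta$. They require the class parameters to be known. Unlike [4], we do not control the dependence of the constants on $D$.

**Method and credit.** We test local polynomial patches, as in [1], through moment conditions that are linear in the residual of the patch. These moments are estimated without bias by Hermite polynomials, as for mixtures [12, 14] and algebraic sets [8]. The gain from compact support in deconvolution appears in [13, 14, 3], and our treatment of unknown variance is in the spirit of [12]. The main new step is that one family of localized test polynomials has the optimal variance in all four regimes.

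## 3. From local moments to Hausdorff distance

Let $N\ge N_0$ be an integer, where $N_0$ is a large constant. Put $h=1/N$ and $\omega_x(y)=1+N|y-x|$, and write $G(S)=\int S\,dG$.

The charts give $G(B(x,t))\le Ct^d$ for all $x$ and $t$. Summing over dyadic shells, and using that the charts have Jacobian at least one, we obtain
$$G(\omega_x^{-d-1})\le Ch^d,\qquad G(S)\ge a\int_{|t|\le h}S(\Phi_z(t))\,dt\quad(S\ge0,\ z\in M).\tag{1}$$

**The kernel.** Let $\mathrm{Ch}_N$ be the Chebyshev polynomial of degree $N$, and set
$$k_N(t)=\frac{\mathrm{Ch}_N(1+2/N^2)-\mathrm{Ch}_N(1-2t^2)}{1+N^2t^2}.$$
The numerator vanishes at $t^2=-1/N^2$, so $k_N$ is a polynomial in $t^2$. Since
$$\mathrm{Ch}_N(1+2/N^2)=\cosh(2N\operatorname{arsinh}(1/N))\in[3,4],$$
the numerator lies in $[2,5]$ for $|t|\le1$.

Fix an even integer $m$ with $2m\ge2\beta+D+1$. For $|x|\le1$ put $K_x(y)=k_N\big(|y-x|/(3\sqrt D)\big)^m$. This is a nonnegative polynomial of degree at most $2mN$, and
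$$c\,\omega_x^{-2m}\le K_x\le C\omega_x^{-2m}\quad\text{on }[-2,2]^D.\tag{2}$$

**Patches.** A patch is a triple $\theta=(x,[E\ F],p)$. Its centre $x$ lies in $B(0,1)$, and $[E\ F]$ is a frame. The polynomial $p:\mathbb R^d\to\mathbb R^{D-d}$ has coefficients in $[-L,L]$ and only monomials of degrees $2,\dots,\ell$. The residual of the patch is
$$P_\theta(y)=F^T(y-x)-p(E^T(y-x)).$$
Let $\Theta_N$ be an $h^\beta$-net of this compact finite-dimensional parameter set, with $|\Theta_N|\le N^C$.

The *test functions* of $\theta$ are
$$K_x,\qquad V_x=N^2|y-x|^2K_x,\qquad T_{\gamma,j}=(N(y-x))^\gamma P_{\theta,j}K_x\quad(|\gamma|\le\ell,\ j\le D-d).$$
Set $\lambda_S=1$ for $S=K_x,V_x$, and $\lambda_S=h$ for $S=T_{\gamma,j}$. Since $|P_\theta|\le Ch\,\omega_x^\ell$, wherever (2) holds we have
$$|S|\le C\lambda_S\,\omega_x^{-D-1}.\tag{3}$$
Define $\|g\|_x^2=h^{-d}G(K_x|g|^2)$ and the *misfit* $\delta_\theta=\|P_\theta\|_x$. By (1) and (2),
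$$\delta_\theta\le Ch,\qquad G(T_{\gamma,j}^2)\le Ch^d\delta_\theta^2.\tag{4}$$

**Lemma 5.** *There is $c_1>0$ such that for each $z\in M\cap B(0,1)$, some $\theta\in\Theta_N$ satisfies $|x-z|\le h^\beta$, $|P_\theta|\le Ch^\beta\omega_x^\beta$ on $M$, and*
$$G(K_x)\ge4c_1h^d,\quad G(V_x)\le Ch^d,\quad |G(T_{\gamma,j})|\le Ch^{d+\beta},\quad\delta_\theta\le Ch^\beta .$$

*Proof.* Consider the patch formed by $z$, the frame at $z$ and the degree-$\ell$ Taylor polynomial of $f_z$. Its residual is at most $C|y-z|^\beta$ on $M$. For $|y-z|\le r$ this is Taylor's theorem. For $|y-z|>r$ it holds because the residual has bounded coefficients and degree less than $\beta$.

Moving to the nearest element of $\Theta_N$ changes the residual by at most $Ch^\beta(1+|y-x|)^\ell$. This gives the pointwise bound. The remaining bounds follow from (1) and (2). ∎

**Lemma 6.** *Suppose $G(K_x)\ge c_1h^d/2$. Then*
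$$\delta_\theta\le C\big(h^\beta+h^{-d}\max_{\gamma,j}|G(T_{\gamma,j})|\big).\tag{5}$$
*If also $\delta_\theta\le\Lambda h^\beta$ with $\Lambda\ge1$, and $N\ge N_0(\Lambda)$, then $\mathrm{dist}(x,M)\le C\Lambda h^\beta$.*

*Proof.* By (1) and (2), $G(K_x)\le Ch^d/(1+N\,\mathrm{dist}(x,M))$. Hence some $z\in M$ has $|z-x|\le C_0h$.

The function $w=P_\theta\circ\Phi_z$ has bounded $C^\beta$ norm. Let $\tilde w$ be its degree-$\ell$ Taylor polynomial at $0$, and put $Q(y)=\tilde w(E_z^T(y-z))$. As in Lemma 5, $|P_\theta-Q|\le C|y-z|^\beta$ on $M$. Therefore $\|P_\theta-Q\|_x\le Ch^\beta$.

Let $\Gamma$ be the largest absolute coefficient of $t\mapsto\tilde w(ht)$. By (1), (2) and the equivalence of norms on polynomials of degree at most $\ell$,
$$\|Q\|_x^2\ge c\int_{|t|\le1}|\tilde w(ht)|^2dt\ge c\Gamma^2 .$$
Since $N|z-x|\le C_0$, each $Q_j$ is a combination of the monomials $(N(y-x))^\gamma$ with coefficients at most $C\Gamma\le C\|Q\|_x$. Thus
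$$\|Q\|_x^2=\langle Q,P_\theta\rangle_x+\langle Q,Q-P_\theta\rangle_x\le C\|Q\|_x\big(h^{-d}\max|G(T_{\gamma,j})|+h^\beta\big),$$
which proves (5).

Now suppose $\delta_\theta\le\Lambda h^\beta$. Then $\Gamma\le C\Lambda h^\beta$, so $\|Dw(0)\|\le C\Lambda h^{\beta-1}$. Also $Dw(0)=F^TE_z+O(h)$, because $Dp(0)=0$. For large $N$ it follows that $\|F^TE_z\|\le1/2$, and hence $\|(E^TE_z)^{-1}\|\le2$.

Uniformly on $|t|\le4C_0h$ we have $f_z(t)=o(h)$. So
$$t\mapsto(E^TE_z)^{-1}E^T\big(x-z-F_zf_z(t)\big)$$
maps this ball into itself. By Brouwer's theorem it has a fixed point $t$. The point $y=\Phi_z(t)\in M$ satisfies $E^T(y-x)=0$. Consequently
$$|y-x|=|P_\theta(y)|\le|\tilde w(t)|+Ch^\beta\le C\Lambda h^\beta.\qquad∎$$

## 4. The estimator

Suppose for now that an upper bound $\bar\sigma\ge\sigma$ is known.

**Proposition 7.** *There are constants $A\ge1,N_0,C$ with the following property. If $N\ge N_0$ is an integer, $\alpha\in(0,1)$ and*
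$$n\ge\log(N/\alpha)\,\psi_{\bar\sigma}(AN),\tag{6}$$
*then an estimator $\hat M\subset B(0,1)$ built from $N,\alpha,\bar\sigma$ satisfies $\mathbb P(\mathrm{Haus}(\hat M,M)>CN^{-\beta})\le\alpha$ for all $G\in\mathcal G$ and $\sigma\le\bar\sigma$.*

### 4.1 Removing the noise from a test function

For a polynomial $S$ and $u\in\mathbb R$, let $H_uS=\sum_k(u\Delta/2)^kS/k!$. These operators form a group, and $H_uS(y)=\mathbb ES(y+\sqrt uZ)$ when $u\ge0$. For a trial variance $v\in[0,\bar\sigma^2]$ put
$$u=\sigma^2-v,\qquad\mu_v(S)=\mathbb E\,H_{-v}S(Y)=G(H_uS).$$
Let $\mathcal E(s)=(1+C_1sN)^{C_1N}$, with $C_1$ a large constant. For $s\ge0$ we have $1+sN^2\le\mathcal E(s)\le\exp(C_1^2sN^2)$.

**Lemma 8.** *Every test function $S$ satisfies*
$$|\mu_v(S)-G(S)|\le C\lambda_Sh^d\,|u|N^2\,\mathcal E(|u|),\tag{7}$$
$$\mathbb E\,(H_{-v}S(Y))^2\le2G(S^2)+C\lambda_S^2h^d\,\bar\sigma^2N^2\,\mathcal E(\bar\sigma^2)^3.\tag{8}$$

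*Proof.* Bernstein's growth inequality says that a univariate polynomial $g$ of degree at most $k$ satisfies $|g(2\cos w)|\le e^{k|\operatorname{Im}w|}\sup_{[-2,2]}|g|$. For $t\in[-1,1]$ and $\zeta\in\mathbb C$, we can write $t+\zeta=2\cos w$ with $|\operatorname{Im}w|\le C|\zeta|$. Applying this in each coordinate, a polynomial of degree at most $CN$ on $\mathbb R^D$ satisfies
$$|g(y+\zeta)|\le e^{CN|\zeta|}\sup_{[-2,2]^D}|g|\qquad(|y|\le1,\ \zeta\in\mathbb C^D).$$

Apply this to $S$ and to each $(N(y_i-x_i))^{d+1}S$. All of these are bounded by $C\lambda_S$ on the cube, by (3). Since $\omega_x(y)\le(1+N|y+\zeta-x|)e^{N|\zeta|}$, we obtain
$$|S(y+\zeta)|\le C\lambda_S\,\omega_x(y)^{-d-1}e^{CN|\zeta|}.$$
Cauchy's estimate on a polydisc of radius $|\nu|/N$ now gives, for every multi-index $\nu$,
$$|\partial^\nu S(y)|\le C\lambda_S(CN)^{|\nu|}\omega_x(y)^{-d-1}\qquad(|y|\le1).$$

All series below terminate by index $J=(2m+\ell+2)N$, which bounds the degree of $S$. From $k!\ge(k/e)^k$ and $\binom Jk\ge(J/k)^k$ we get
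$$\sum_{k\le J}\frac{(CsN^2)^k}{k!}\le\Big(1+\frac{eCsN^2}{J}\Big)^J\le\mathcal E(s).\tag{9}$$
Therefore, on $B(0,1)$,
$$|H_uS-S|\le C\lambda_S|u|N^2\mathcal E(|u|)\,\omega_x^{-d-1},\qquad|\partial^\nu H_uS|\le C\lambda_S(CN)^{|\nu|}\mathcal E(|u|)\,\omega_x^{-d-1}.$$
The first bound and (1) give (7).

Parseval's identity for Hermite polynomials gives
$$\mathbb E\big[(H_{-v}S(Y))^2\mid X\big]=\sum_\nu\frac{\sigma^{2|\nu|}}{\nu!}\big(\partial^\nu H_uS(X)\big)^2 .$$
Write $\bar{\mathcal E}=\mathcal E(\bar\sigma^2)$ and note that $|u|\le\bar\sigma^2$. The term $\nu=0$ has expectation at most $2G(S^2)+C\lambda_S^2h^d\bar\sigma^4N^4\bar{\mathcal E}^2$. By (9), the other terms contribute at most $C\lambda_S^2h^d\bar\sigma^2N^2\bar{\mathcal E}^3$. Since $\bar\sigma^2N^2\le\bar{\mathcal E}$, (8) follows. ∎

Let $v$ range over the multiples of $h^{\beta+1}$ in $[0,\bar\sigma^2]$, and let $S$ range over the test functions of the patches in $\Theta_N$. The number $n_t$ of pairs $(S,v)$ is at most $N^C(1+\bar\sigma^2)$. Put
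$$n_b=\lceil8\log(n_t/\alpha)\rceil\le C\log(N/\alpha)\bar{\mathcal E}.$$
For $A\ge4C_1$, condition (6) implies
$$n_b/n\le CA^{-1}h^d(1+\bar\sigma^2N^{2\beta})^{-1}\bar{\mathcal E}^{-3}.$$

Form $n_b$ disjoint blocks of $\lfloor n/n_b\rfloor$ observations. Let $\hat\mu_v(S)$ be a median of the block means of $H_{-v}S(Y_i)$. By Chebyshev's and Hoeffding's inequalities, its squared error exceeds $8\operatorname{Var}(H_{-v}S(Y))\,n_b/n$ with probability at most $e^{-n_b/8}$.

Combining this with (8), (4) and a union bound, we find that with probability at least $1-\alpha$, for all $\theta$ and $v$,
$$|\hat\mu_v(S)-\mu_v(S)|\le\begin{cases}\eta h^d,&S=K_x,V_x,\\ \eta h^d(\delta_\theta+h^\beta),&S=T_{\gamma,j},\end{cases}\tag{10}$$
where $\eta=CA^{-1/2}$. We will choose $\eta\le\min(c_1,1)$ small by taking $A$ large. The other constants in this section do not depend on $\eta$. Assume (10) for the rest of the section.

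### 4.2 Accepting patches

Call $(\theta,v)$ *accepted* if
$$\hat\mu_v(K_x)\ge2c_1h^d,\qquad\hat\mu_v(V_x)\le A_1h^d,\qquad\max_{\gamma,j}|\hat\mu_v(T_{\gamma,j})|\le A_1h^{d+\beta}.$$
Let $v_0$ be the largest grid value not exceeding $\sigma^2$. At $v_0$ the bias (7) is at most $C\lambda_Sh^{d+\beta-1}$. So for a large constant $A_1$,
$$\text{every patch supplied by Lemma 5 is accepted with }v=v_0.\tag{11}$$

For the converse we need an anti-concentration bound. Since $G(B(y,t))\le Ct^d$ for all $y$ and $t$, the law $G_u$ of $X+\sqrt uZ$ has density at most $Cu^{(d-D)/2}$ for $u>0$. Fubini's theorem in the coordinates of the patch gives
$$G_u\{y:|y-x|\le Rh,\ |P_\theta(y)|\le t\}\le C(Rh)^d(t/\sqrt u)^{D-d}.\tag{12}$$

**Lemma 9.** *There is $A_2\ge1$ such that the following holds for small enough $\eta$. Let $\Lambda\ge1$ and $N\ge N_0(\Lambda)$. If $(\theta,v)$ is accepted and $v\le\sigma^2+\Lambda h^{\beta+1}$, then*
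$$\mathrm{dist}(x,M)\le C\Lambda h^\beta,\qquad\sigma^2-v\le A_2\Lambda h^{\beta+1}.$$

*Proof.* Write $\delta=\delta_\theta$. Acceptance and (10) give
$$\mu_v(K_x)\ge c_1h^d,\qquad\mu_v(V_x)\le Ch^d,\qquad|\mu_v(T_{\gamma,j})|\le Ch^d(h^\beta+\eta\delta).\tag{13}$$
We claim that
$$|u|\le Ch(\Lambda h^\beta+\eta\delta).\tag{14}$$
For $u\le0$ this follows from the hypothesis.

For $u>0$, $\mu_v$ is integration against the positive measure $G_u$. The region $|y-x|>Rh$ contributes at most $\mu_v(V_x)/R^2$ to $\mu_v(K_x)$. For a large constant $R$, (13) and (2) therefore give $G_u(B(x,Rh))\ge ch^d$. By (12), at least half of this mass lies where $|P_\theta|>c'\sqrt u$. As $K_x\ge c$ on the ball and $K_x\ge0$ everywhere,
$$\mu_v(K_x|P_\theta|^2)\ge ch^du .$$
On the other hand $P_\theta(x)=0$, so each $P_{\theta,j}$ is a combination of the monomials $(N(y-x))^\gamma$ with coefficients $O(h)$. Hence
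$$\mu_v(K_x|P_\theta|^2)\le Ch\max|\mu_v(T_{\gamma,j})|.$$
Together with (13), this proves (14).

By (14) and (4), $|u|N^2\le C(\Lambda h^{\beta-1}+\eta)$. For small $\eta$ and large $N$, (7) and (13) then give $G(K_x)\ge c_1h^d/2$ and
$$|G(T_{\gamma,j})|\le|\mu_v(T_{\gamma,j})|+Ch^{d-1}|u|\le Ch^d(\Lambda h^\beta+\eta\delta).$$
Now (5) yields $\delta\le C(\Lambda h^\beta+\eta\delta)$. For small $\eta$ this means $\delta\le C\Lambda h^\beta$. Lemma 6 and (14) give the two conclusions. ∎

**Proof of Proposition 7.** Let $\hat v$ be the smallest grid value at which some patch is accepted. Define
$$\hat M=\{\text{centres of patches accepted with some }v\le\hat v+A_2h^{\beta+1}\}.$$
If nothing is accepted, set $\hat M=\{0\}$.

By (11), $\hat v\le v_0\le\sigma^2$. Lemma 9 with $\Lambda=1$ gives $\sigma^2\le\hat v+A_2h^{\beta+1}$. Thus $v_0$ is among the values used, and every point of $M$ is within $h^\beta$ of $\hat M$.

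Every value used is at most $\sigma^2+A_2h^{\beta+1}$. Lemma 9 with $\Lambda=A_2$ therefore puts every point of $\hat M$ within $Ch^\beta$ of $M$. ∎

**Proof of the upper bound in Theorem 1.** Take $\bar\sigma=\sigma$, $N=\lfloor N_*/((1+\beta)A)\rfloor$ and $\alpha=N^{-\beta}$. If $N<N_0$, then $N_*$ is bounded and $\hat M=\{0\}$ suffices. Otherwise $n=\Psi_\sigma(N_*)$, and (6) holds because $\psi_\sigma(tN)\ge t\psi_\sigma(N)$ for $t\ge1$. The loss never exceeds $2$, so the risk is at most $CN^{-\beta}+2\alpha$. ∎

## 5. Proof of Theorem 2

We may assume that $n$ is large, since otherwise $\hat M=\{0\}$ and $\hat\rho=2$ suffice. Halving the sample changes $N_*$ by at most a constant factor, so we may also assume that two independent samples of size $n$ are available. The first is used to find $\bar\sigma$.

Consider the integers $N_0\le N\le(\bar n/A_3)^{1/d}$. Say that $N$ *passes* if, for some $\theta\in\Theta_N$, the slab
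$$\{y:|y-x|\le h,\ |P_\theta(y)|\le A_4h^\beta\}$$
contains at least $c_2nh^d$ observations. Slab counts of this kind appear in [6].

If $\sigma\le h^\beta$, take a patch from Lemma 5. For large $A_4$, its slab contains $Y$ whenever $|X-x|\le h/2$ and $|Z|\le1$. Its probability is therefore at least $2c_2h^d$, for a suitable $c_2>0$. If instead $\sigma>A_5h^\beta$ with $A_5$ large, then (12) shows that every slab has probability at most $c_2h^d/2$.

There are at most $n^C$ slabs. In either case, Chernoff's bound makes the probability of a misleading count at most $e^{-cnh^d}\le n^{-cA_3}$. Choose $A_3$ large. With probability at least $1-n^{-\beta}$, every $N$ in the range with $\sigma\le N^{-\beta}$ passes, and every passing $N$ has $\sigma\le A_5N^{-\beta}$.

Set $\bar\sigma=\min(1,A_5N^{-\beta})$ for the largest passing $N$, and $\bar\sigma=1$ if none passes. On the event above,
$$\sigma\le\bar\sigma\le C\max(\sigma,\bar n^{-\beta/d}).$$
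For $t\ge1$ we have $\Psi_{t\sigma}(N)\le\Psi_\sigma(t^2N)$, so $N_*(n,t\sigma)\ge t^{-2}N_*(n,\sigma)$. With the first row of the table, this gives $N_*(n,\bar\sigma)\ge cN_*(n,\sigma)$.

Now apply the estimator of Section 4, tuned to $\bar\sigma$, to the second sample. Its risk is at most $CN_*^{-\beta}+2n^{-\beta}\le CN_*^{-\beta}$.

For the confidence statement, apply Proposition 7 at level $\alpha/2$, with the largest $N$ allowed by (6), and put $\hat\rho=CN^{-\beta}$. If no $N\ge N_0$ is allowed, use $\hat M=\{0\}$ and $\hat\rho=2$. Since $\log(2N/\alpha)\le C_\alpha\log(eN)$, we have $\hat\rho\le C_\alpha N_*(n,\bar\sigma)^{-\beta}$. The total failure probability is at most $\alpha/2+n^{-\beta}\le\alpha$. ∎

## 6. Proof of the lower bound in Theorem 1

We use only that $n\le\Psi_\sigma(N_*)$. Replacing $N_*$ by its maximum with a constant, we may assume that it is large.

We will use the following standard stability property. Let $M_0\subset B(0,1/2)$ be a fixed compact smooth $d$-manifold without boundary, with uniform law $G_0$. If $\|\Xi-\mathrm{id}\|_{C^\beta(\mathbb R^D)}$ is below a small constant, then the image of $G_0$ under $\Xi$ lies in $\mathcal G$, for class parameters depending only on $M_0$ and $\beta$. Indeed, $\Xi$ is bi-Lipschitz with derivative close to the identity, which bounds the density. Composing the charts of $M_0$ with $\Xi$ and applying the $C^\beta$ inverse function theorem gives the new charts.

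Put $s=\sigma^2N_*^2$. In both cases below, $A$ is a large constant chosen before the lower bound on $N_*$. The resolution $N$ is about $AN_*$, and $h=1/N$, $\epsilon=c_0h^\beta$, with $c_0\le1$ small enough for the stability property to apply.

### Case 1: $s\le(\beta-1)\log N_*$

Let $N=AN_*$ and $J=\lfloor\sigma^2N^2\rfloor$. Fix $\chi_0\in C_c^\infty(0,1)$ with $0\le\chi_0\le1=\chi_0(1/2)$, and define
$$\phi_1(t)=\binom J{\lfloor J/2\rfloor}^{-1}\sum_{k=0}^J(-1)^k\binom Jk\chi_0(Nt-k),\qquad\phi(t)=\phi_1(t_1)\prod_{i=2}^d\chi_0(Nt_i).$$
The function $\phi$ is supported in the cell $[0,(J+1)h]\times[0,h]^{d-1}$. It is a sum of bumps of height at most one on disjoint cubes of side $h$. At the centre of one cube, $|\phi|=1$.

Choose $M_0$ whose intersection with $[0,\rho]^d\times[-\rho,\rho]^{D-d}$ is the flat cube $[0,\rho]^d\times\{0\}$, for a constant $\rho>0$. Pack $I\ge cN^d/(J+1)$ translates of the cell into this cube. Each has $G_0$-mass $p_0\le C(J+1)h^d$.

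For $\xi\in\{0,1\}^I$, displace cell $j$ in the direction $e_{d+1}$ by $\xi_j\epsilon$ times the corresponding translate of $\phi$. With a fixed cutoff in the normal variables, this displacement has $C^\beta$ norm at most $Cc_0$. We obtain measures $G_\xi\in\mathcal G$ whose supports are pairwise at Hausdorff distance at least $\epsilon$.

Let $Q_0$ and $Q_1$ be the laws of $Y$ given that its latent point comes from a given cell, respectively undisplaced and displaced. Write $\mathrm{Hel}^2=\int(\sqrt{dQ_0}-\sqrt{dQ_1})^2\le2$ and $\kappa=\epsilon/\sigma\in(0,\infty]$. We claim that
$$\mathrm{Hel}^2\le\kappa^2(2^{-J}+\kappa^2)\qquad\text{if }\kappa\le1.\tag{15}$$

Let $U$ be uniform on the cell, let $Y'=U+\sigma Z'$ be the first $d$ coordinates of $Y$, and let $\zeta$ be coordinate $d+1$ divided by $\sigma$. Under $Q_0$, $\zeta$ is standard normal and independent of $Y'$. The Hermite generating function gives
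$$\frac{dQ_1}{dQ_0}=\sum_{k\ge0}\frac{\kappa^k}{k!}\,\mathbb E[\phi(U)^k\mid Y']\,\mathrm{He}_k(\zeta).\tag{16}$$
Using orthogonality, $|\phi|\le1$ and the independence of the coordinates,
$$\mathrm{Hel}^2\le\chi^2(Q_1\|Q_0)\le\kappa^2\,\mathbb E\big|\mathbb E[\phi(U)\mid Y']\big|+\kappa^4\le\kappa^2\frac{\|\phi_1*\varphi_\sigma\|_1}{(J+1)h}+\kappa^4,$$
where $\varphi_\sigma$ is the $N(0,\sigma^2)$ density.

Now $\phi_1$ is a normalized $J$-th difference of $\chi_0(N\cdot)$ with step $h$. Move the difference onto $\varphi_\sigma$. Since $\|\varphi_\sigma^{(J)}\|_1\le\sigma^{-J}\sqrt{J!}\le N^J$,
$$\|\phi_1*\varphi_\sigma\|_1\le\binom J{\lfloor J/2\rfloor}^{-1}h\cdot h^J\|\varphi_\sigma^{(J)}\|_1\le(J+1)h\,2^{-J}.$$
This proves (15).

Next we claim, with $C$ independent of $A\ge2$, that
$$(J+1)e^s(1+\kappa^{-2})\,\mathrm{Hel}^2\le C.\tag{17}$$
Note that $s\le(J+1)/4$. If $J=0$, the claim follows from (15) and $\mathrm{Hel}^2\le2$. If $J\ge1$, then $\sigma\ge h$ and $\kappa\le N_*^{1-\beta}$. The left side of (17) is then at most
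$$2(J+1)e^{(J+1)/4}2^{-J}+2(J+1)N_*^{1-\beta}.$$
This is bounded once $N_*$ is large, since $J\le A^2(\beta-1)\log N_*$.

Because $n\le N_*^d\log(eN_*)(1+\kappa^{-2})e^s$, (17) gives, for large $A$ and then large $N_*$,
$$np_0\,\mathrm{Hel}^2\le CA^{-d}\log(eN_*)\le\tfrac18\log I.\tag{18}$$

We finish with a hypercube argument, which for $\sigma=0$ is the empty-cell idea behind [9]. Give $\xi$ the uniform prior, and reveal the cell, if any, from which each observation came. Let $n_j$ be the cell counts and $\varrho=1-\mathrm{Hel}^2/2$. Given the labels, the $I$ testing problems are independent. By Le Cam's inequality, problem $j$ has Bayes error at least $\varrho^{2n_j}/4$. So the probability of recovering $\xi$ is at most $\mathbb E\prod_j(1-\varrho^{2n_j}/4)$.

This expectation is nondecreasing in the sample size. A Poisson$(4n)$ sample size is at least $n$ with probability at least $1/2$, and it makes the counts independent. The recovery probability is therefore at most
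$$2\Big(1-\tfrac14e^{-4np_0(1-\varrho^2)}\Big)^I\le2e^{-\sqrt I/4}\le\tfrac12,$$
by (18) and $1-\varrho^2\le\mathrm{Hel}^2$. An estimator with error less than $\epsilon/2$ recovers $\xi$. Hence, under some $G_\xi$, the error is at least $\epsilon/2$ with probability at least $1/2$.

### Case 2: $s>(\beta-1)\log N_*$

Put $\Omega=(1+\sigma^2N_*)^{N_*}$. Then $\Omega\ge2^{\min(s,N_*)}\ge N_*^c$ and $\Omega\ge1+\sigma^2$. Consequently
$$n\le N_*^{d+1+2\beta}(1+\sigma^2)\,\Omega\le\Omega^C.\tag{19}$$

Let $N=\lceil AN_*\rceil$, and let $M_0$ be the sphere of radius $1/2$ in $\mathbb R^{d+1}\times\{0\}$. Write $\vartheta(y)$ for the polar angle in the $(y_1,y_2)$-plane and $R_\vartheta$ for rotation of that plane. Fix a smooth compactly supported cutoff $0\le\chi\le1$ that is invariant under these rotations, vanishes near $\{y_1=y_2=0\}$, and equals one at $e_1/2$. Let $G_\pm\in\mathcal G$ be the images of $G_0$ under
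$$y\mapsto\big(1\pm\epsilon\chi(y)\cos(N\vartheta(y))\big)y .$$

The point $(1+\epsilon)e_1/2$ lies in the support $M_+$. Any point of $M_-$ within distance $\epsilon$ of it has $|N\vartheta|\le\pi/2$, and so has norm at most $1/2$. Hence $\mathrm{Haus}(M_+,M_-)\ge\epsilon/2$.

The measure $G_+$ is invariant under $R_{2\pi/N}$, and $G_-$ is its rotation by $\pi/N$. Let $g$ be the density of $Y$ under $G_+$, and let $g_k(y)$ be the Fourier coefficients of $\vartheta\mapsto g(R_\vartheta y)$. These vanish unless $N$ divides $k$. The total variation distance between the two laws of $Y$ thus satisfies
$$\mathrm{TV}\le\sum_{k\in N\mathbb Z\setminus\{0\}}\|g_k\|_1.$$

The function
$$g(R_\zeta y)=(2\pi\sigma^2)^{-D/2}\int\exp\Big(-\frac{|y|^2+|x|^2-2x^TR_\zeta y}{2\sigma^2}\Big)dG_+(x)$$
is entire in $\zeta$, and $\operatorname{Re}R_{\vartheta\pm it}=\operatorname{diag}(\cosh t,\cosh t,1,\dots,1)R_\vartheta$. Completing the square and using $|x|\le1$ gives
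$$\int|g(R_{\vartheta\pm it}y)|\,dy\le\exp\big(\sinh^2t/(2\sigma^2)\big).$$
Shifting the contour in the Fourier integral yields $\|g_k\|_1\le\exp(-|k|t+\sinh^2t/(2\sigma^2))$ for every $t>0$.

Choose $t=\frac12\log(1+\sigma^2N)$. Then $e^{Nt}\ge2$ and
$$\frac{\sinh^2t}{2\sigma^2}=\frac N8\cdot\frac{\sigma^2N}{1+\sigma^2N}\le\frac{Nt}4 .$$
Summing the geometric series gives $\mathrm{TV}\le4e^{-3Nt/4}\le4\Omega^{-3A/8}$. By (19), $n\,\mathrm{TV}\le1/2$ for large $A$. Le Cam's two-point inequality shows that every estimator has error at least $\epsilon/4$, with probability at least $1/4$, under $G_+$ or $G_-$.

In both cases $\epsilon\ge cN_*^{-\beta}$, which completes the proof of Theorem 1. ∎

## 7. Proof of Theorem 3

Constants may now depend on $\sigma$, and $n$ is large.

**Upper bound.** Replace the kernel by
$$K_x(y)=k(N(y-x))^m,\qquad k(y)=\frac{\cosh1-\cos|y|}{1+|y|^2}.$$
Now (2) and (3) hold on all of $\mathbb R^D$. For $G\in\mathcal G_{\rm loc}$, (1) holds for $|x|\le1$ and for $z\in M$ within $O(h)$ of $B(0,1)$. These are the only cases used in Lemmas 5 and 6, so both lemmas remain valid.

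The function $k$ extends to an entire function on $\mathbb C^D$. It satisfies $|k(\zeta)|\le Ce^{|\operatorname{Im}\zeta|}$, because $|\operatorname{Im}\sqrt{\zeta^T\zeta}|\le|\operatorname{Im}\zeta|$. By the Paley–Wiener–Schwartz theorem, every test function $S$ has Fourier transform supported in $B(0,mN)$. Also $\|S\|_1\le C$, by (3).

Define $\tilde S$ by multiplying this Fourier transform by $e^{\sigma^2|\xi|^2/2}$. Then
$$\mathbb E\tilde S(Y)=G(S),\qquad\|\tilde S\|_\infty\le CN^De^{\sigma^2m^2N^2/2}.$$
Take $N=\lfloor\sqrt{\log n}/(2m\sigma)\rfloor$, so that the exponential is at most $n^{1/8}$. By Chebyshev's inequality and a union bound, with probability at least $1-n^{-1/3}$ every sample mean of $\tilde S$ is within $n^{-1/8}=o(h^{d+\beta})$ of $G(S)$.

Apply the acceptance rule of Section 4.2 to these sample means. Let $\hat M$ be the set of accepted centres, or $\{0\}$ if there are none. On the event above, Lemmas 5 and 6 give $\mathrm{Haus}_{\rm loc}(\hat M,M)\le Ch^\beta$. The loss is always at most $2$, so the risk is $O((\log n)^{-\beta/2})$.

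**Lower bound.** We use a cosine construction, as in [6]. Put
$$\tau^2=\sigma^2/(1+\sigma^2),\qquad N=2\sqrt{\log n}/\tau,\qquad\epsilon=c_0N^{-\beta}.$$
Let $G_\pm\in\mathcal G_{\rm loc}$ be the laws of $(U,\pm\epsilon\cos(NU_1),0,\dots,0)$, where $U\sim N(0,I_d)$.

Given $Y'$, the variable $U_1$ is Gaussian with variance $\tau^2$. For odd $k$, $\cos^k(NU_1)$ is a convex combination of the functions $e^{ijNU_1}$ with $j$ odd. Therefore
$$\big|\mathbb E[\cos^k(NU_1)\mid Y']\big|\le e^{-\tau^2N^2/2}=n^{-2}.$$
In the expansion (16), the even terms of the two likelihood ratios agree. Hence
$$\mathrm{TV}\le n^{-2}\sum_{k\text{ odd}}(\epsilon/\sigma)^k/\sqrt{k!}\le Cn^{-2}.$$

The point $\epsilon e_{d+1}\in M_+$ is at distance at least $\epsilon$ from $M_-$. So no set has local loss less than $\epsilon/2$ for both manifolds. Le Cam's inequality completes the proof. ∎

## 8. Proof of Corollary 4

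We follow Schwartz's testing argument, and constants may depend on $\sigma$ and $k$. Put $\gamma=k/(k+2)$ and fix $\gamma'\in(\gamma,1)$. Let $p_G$ be the density of $Y$ under $G$.

The set $\mathcal U=\{G:W_2(G,G_0)\le n^{-1/(k+2)}\}$ has prior mass at least $e^{-n^\gamma}$. Convexity of the Kullback–Leibler divergence gives $\mathrm{KL}(p_{G_0}\|p_G)\le W_2^2(G_0,G)/(2\sigma^2)$. By convexity again, the divergence from the true law of the sample to the prior mixture over $\mathcal U$ is $O(n^\gamma)$. The positive part of a log-likelihood ratio has mean at most $\mathrm{KL}+1$. Markov's inequality therefore gives, with probability tending to one,
$$\int\prod_i\frac{p_G}{p_{G_0}}(Y_i)\,d\Pi(G)\ge e^{-n^{\gamma'}}.\tag{20}$$

Apply Proposition 7 with $\bar\sigma=\sigma$ and $\alpha=e^{-2n^{\gamma'}}$. Condition (6) permits $N\asymp\log n/\log\log n$. Let $\rho_n=CN^{-\beta}$ be the resulting error bound.

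The event $\{\mathrm{Haus}(\hat M,M_0)\le\rho_n\}$ has probability at least $1-\alpha$ under $G_0$. It has probability at most $\alpha$ under every $G$ with $\mathrm{Haus}(M,M_0)>2\rho_n$. By Fubini's theorem and (20), the posterior mass of these $G$ has expectation at most $o(1)+\alpha e^{n^{\gamma'}}\to0$. The ball of radius $3\rho_n$ around $\hat M$ thus has credibility and coverage tending to one. ∎

Priors satisfying the hypothesis for every $G_0$ exist. The class $\mathcal G$ has $W_2$-nets of mesh $t$ with at most $\exp(Ct^{-D-1})$ elements. It suffices to mix the uniform distributions on nets of mesh $2^{-j}$ with weights $2^{-j}$.

## Appendix: the four regimes

For $t\ge1$ we have $\Psi_\sigma(tN)\ge t\Psi_\sigma(N)$. Writing a tabulated rate as $N^{-\beta}$, it therefore suffices to show that $\Psi_\sigma(cN)\lesssim n\lesssim\Psi_\sigma(CN)$.

*Rows 1 and 2.* Here $\sigma N\le1$, so $(1+\sigma^2N)^N\in[1,e]$. Also $\log(eN)\asymp\log n$ and $N^d(1+\sigma^2N^{2\beta})\asymp\bar n$. Thus $\Psi_\sigma(N)\asymp n$.

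*Row 3.* Put $\lambda=\log(e\bar n\sigma^q)$, so that $N=\sqrt\lambda/\sigma$ and $\sigma^2N\le1$. For fixed $t>0$, the logarithm of $(1+\sigma^2tN)^{tN}$ lies between $\min(t,t^2)\lambda\log2$ and $t^2\lambda$. The remaining factors of $\Psi_\sigma(tN)$ have product of order $\sigma^{-q}\lambda^{1+q/2}\log(eN)$. Compare this with $n\asymp\sigma^{-q}e^\lambda\log n$, using $\log(eN)\lesssim\log n\lesssim\lambda\log(eN)$, and take $t$ small or large.

*Row 4.* Here $N\log(1+\sigma^2N)\asymp\log n$. The logarithm of $(1+\sigma^2tN)^{tN}$ is therefore at most $Ct\log n$ for $t\le1$, and at least $ct\log n$ for $t\ge1$. The remaining factors are polylogarithmic in $n$.

## References

1. E. Aamari and C. Levrard. Nonasymptotic rates for manifold, tangent space and curvature estimation. *Ann. Statist.* 47 (2019).
2. Y. Aizenbud and B. Sober. Non-parametric estimation of manifolds from noisy data. Preprint (2021).
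3. J. Capitao-Miniconi, É. Gassiat and L. Lehéricy. Support and distribution inference from noisy data. arXiv:2304.09452.
4. C. Fefferman, S. Ivanov, M. Lassas and H. Narayanan. Fitting a manifold of large reach to noisy data. arXiv:1910.05084.
5. C. Fefferman, S. Ivanov, M. Lassas and H. Narayanan. Fitting a manifold to data in the presence of large noise. arXiv:2312.10598.
6. C. Genovese, M. Perone-Pacifico, I. Verdinelli and L. Wasserman. Manifold estimation and singular deconvolution under Hausdorff loss. *Ann. Statist.* 40 (2012), 941–963.
7. C. Genovese, M. Perone-Pacifico, I. Verdinelli and L. Wasserman. Nonparametric ridge estimation. *Ann. Statist.* 42 (2014), 1511–1545.
8. A. González-Sanz, G. Mordant, Á. Samperio and B. Sen. Estimation of algebraic sets: extending PCA beyond linearity. arXiv:2508.01976.
9. A. Kim and H. Zhou. Tight minimax rates for manifold estimation under Hausdorff loss. *Electron. J. Stat.* 9 (2015).
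10. R. Li and Z. Yao. Curvature-driven manifold fitting under unbounded isotropic noise. arXiv:2601.10133.
11. W. Li and S. Ghosal. Posterior contraction and credible sets for filaments of regression functions. arXiv:1803.03898.
12. B. Lindsay. Moment matrices: applications in mixtures. *Ann. Statist.* 17 (1989).
13. A. Meister. Deconvolving compactly supported densities. *Math. Methods Statist.* 16 (2007).
14. Y. Wu and P. Yang. Optimal estimation of Gaussian mixtures via denoised method of moments. *Ann. Statist.* 48 (2020).
15. Z. Yao, J. Su, B. Li and S.-T. Yau. Manifold fitting. Preprint (2023).
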